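# The complexity of exponential random graphs at all temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every dense exponential random graph model, with subgraph weights of any sign and with vertex covariates, can be sampled in total variation in quasi-polynomial time. Its partition function can be approximated within a factor $1\pm\varepsilon$ in the same time. Under the randomized Exponential Time Hypothesis, quasi-polynomial time is necessary for this class. For ferromagnetic models without covariates we obtain polynomial time at every parameter value, including critical and coexistence points. This solves a problem left open by Bresler, Nagaraj and Nichani.

## 1. Introduction

Identify a graph on $[n]$ with its adjacency matrix $x$, which has zero diagonal. A dense exponential random graph model (ERGM) is the law $\mu(x)=e^{n^2T(x)}/Z$, where

$$
T(x)=\sum_H n^{-v(H)}\sum_{\phi:V(H)\to[n]}\beta_H\big((z_{\phi(a)})_{a\in V(H)}\big)\prod_{ab\in E(H)}x_{\phi(a)\phi(b)}. \tag{1}
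$$

An instance is *$B$-bounded* if $H$ ranges over simple graphs with at most $B$ vertices, the covariates $z_i$ lie in $[0,1]^B$, and each $\beta_H$ is a polynomial of degree at most $B$ with coefficients in $[-B,B]$. All data are rational. By Möbius inversion, this class also covers injective and induced subgraph counts, after enlarging $B$.

The classical ERGM has constant weights $\beta_H$. It is *ferromagnetic* if $\beta_H\ge0$ whenever $H$ has at least two edges.

An algorithm *solves* an instance to accuracy $\varepsilon$ if it outputs both

- a graph whose law is within total variation distance $\varepsilon$ of $\mu$, and
- a number that lies in $(1\pm\varepsilon)Z$ with probability at least $3/4$.

### Previous results

**Ferromagnetic weights.** Bhamidi, Bresler and Sly [BBS] proved that Glauber dynamics mixes rapidly at high temperature, and that local chains need exponential time at low temperature. Bresler, Nagaraj and Nichani [BNN] sample in polynomial time when the scalar variational problem has a unique, nondegenerate maximizer. With several maximizers, they sample individual nondegenerate phases but do not compute their weights. They write: "We leave open the problem of estimating the partition function of the low-temperature ERGM." The special case of edges and two-stars is an Ising model, covered by [JS].

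**Signed weights.** Rapid mixing is known under Dobrushin-type smallness conditions [RR, SS]. Liu, Liu and Lu [LLL] recently obtained dynamical and fluctuation estimates for small signed perturbations of high-temperature ferromagnetic models.

**General weights.** Variational formulas give $\log Z$ up to an additive error $o(n^2)$ [CDi] or $O(n^{2-c})$ [CDe, Eld]; see [MZ] for covariates. Eldan and Gross [EG] approximate $\mu$ by a mixture of stochastic block models, up to changing $o(n^2)$ edges. These results give neither total variation accuracy nor relative accuracy for $Z$.

**Hardness.** Bannister, Devanny and Eppstein [BDE] proved NP-hardness for a different class, in which every pair has its own weight and the weights grow with $n$.

### New results

**Theorem 1.** For every $B$ there is a $C$ such that $B$-bounded instances can be solved to accuracy $\varepsilon$ in randomized time
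$$\exp\big(O((\log n)^C)\big)+\operatorname{poly}(n,1/\varepsilon,\text{input length}).$$

**Theorem 2.** Every fixed classical ferromagnetic ERGM can be solved to accuracy $\varepsilon$ in randomized time $\operatorname{poly}(n,1/\varepsilon)$.

**Theorem 3.** Assume the randomized Exponential Time Hypothesis. For every $C\ge1$ there is a fixed family $(\beta_H)$, with only the covariates as input, for which no randomized algorithm running in time $\exp(O((\log n)^C))$ can sample within total variation distance $1/4$. Nor can such an algorithm approximate $\log Z$ within $n^{2-\delta}$, for any fixed $\delta>0$.

Thus the complexity of the class (1) is quasi-polynomial, with an exponent that must depend on the model. The lower bound uses covariates. We do not decide whether all classical models with signed weights can be solved in polynomial time. Our exponents are large, and we make no claim of practicality.

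### Method

Our starting point is the key idea of [EG]. Derivatives of subgraph counts are scalar products of vertex vectors, and these vectors can be compressed to bounded dimension. The model then splits into block-structured components governed by the equation $p=\sigma(\nabla F(p))$, where $\sigma(t)=1/(1+e^{-t})$.

We apply this compression to the *Hessian*. The resulting components are not product measures, but they mix rapidly, and their mixture matches $\mu$ pointwise up to polynomial factors. There are exponentially many components, indexed by one bounded-dimensional label per vertex. We show that the weight of a component is determined, up to a constant factor, by polylogarithmically many moments of its labels.

We also use the discrete Bochner method [BCDP], weak regularity partitions generated by neighbourhoods [FK, LS], Gaussian localization as in [Eld, KLR], Taylor truncation as in [Bar], and moment matching with dynamic programming as in [DP].

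Throughout, $n$ exceeds a constant depending on the model. Smaller instances are solved by enumeration.

## 2. Tame Hamiltonians

Let $E$ be a set of pairs from $[n]$. For $S\subseteq E$, write $x^S=\prod_{e\in S}x_e$ and $\partial_S=\prod_{e\in S}\partial_e$. We identify functions on $\{0,1\}^E$ with multilinear polynomials.

Fix constants $A$ and $q\ge2$. A real multilinear $F$ of degree at most $q$ is **tame** if, on $[0,1]^E$,

$$|\partial_SF|\le A\,n^{2-|\bigcup S|}\quad\text{for all }S\subseteq E, \tag{2}$$

and $\nabla^2F\preceq I$. Large negative eigenvalues are allowed. Freezing coordinates preserves tameness.

In Sections 2 and 3, expectations refer to $\pi\propto e^F$ on $\{0,1\}^E$. Implied constants depend only on $A$, $q$, and fixed integers such as moment orders and set sizes.

There are $O(n^j)$ ways to enlarge a given set to a set of at most $q$ pairs covering $j$ new vertices. Taylor expansion at $0$ therefore shows that (2) implies, for complex $p$ with $\|p\|_\infty\le2$ and for $e\ne f$,

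$$
\sum_S|\partial_SF(p)|=O(n^2),\qquad \sum_{S\ni e}|\partial_SF(p)|=O(1),\qquad \sum_{S\ni e,f}|\partial_SF(p)|=O(1/n). \tag{3}
$$

Write $J_{ef}=\partial_e\partial_fF$. By (2), $\sum_f\|J_{ef}\|_\infty^2=O(1/n)$.

**Lemma 4.** If $F$ is tame, then $\operatorname{Var}g\le\sum_e\mathbb E(\partial_eg)^2$ for every $g$. One can sample from $\pi$ and approximate $\sum_xe^{F(x)}$ to accuracy $\varepsilon$ in time $\operatorname{poly}(n,1/\varepsilon)$.

*Proof.* Put $s_e=2x_e-1$, $c_e=\sigma(-s_e\partial_eF)$ and $v_e=c_e(1-c_e)$. Let $\nabla_eg$ be the change in $g$ when $x_e$ is flipped. Glauber dynamics has generator $\mathcal Lg=\sum_ec_e\nabla_eg$ and Dirichlet form $\mathcal E(g)=\sum_e\mathbb E\,v_e(\nabla_eg)^2$. The conditional mean of $c_e^2$ given the other coordinates is $v_e$, so

$$\mathbb E(\mathcal Lg)^2=\mathcal E(g)+\sum_{e\ne f}\mathbb E[c_ec_f\nabla_eg\nabla_fg].$$

Fix all coordinates except $e,f$. On the resulting square, $J=J_{ef}$ is constant. We claim that

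$$\pi(x)c_ec_f\,\big[1+Js_es_f(1-c_e)(1-c_f)\big]$$

is constant on the square up to a factor $1+O(J^2)$. Indeed, change $x_e$ from $0$ to $1$. Then $\pi c_e$ is unchanged, and $\log c_f$ changes by $-Js_f(1-c_f)+O(J^2)$. The quantity $s_e(1-c_e)$ increases by exactly $1$, so the logarithm of the bracket changes by $Js_f(1-c_f)+O(J^2)$. The first-order terms cancel. The same holds for $x_f$.

Hence $\pi c_ec_f=R-\pi Js_es_fv_ev_f+O(\pi J^2)$, with $R\ge0$ constant on the square. The sum of $\nabla_eg\nabla_fg$ over the square equals $(\partial_e\partial_fg)^2\ge0$, so the $R$ term can be dropped. Applying $\nabla^2F\preceq I$ to the vector $(s_ev_e\nabla_eg)_e$ gives

$$\mathbb E(\mathcal Lg)^2\ge\mathcal E(g)-\sum_e\mathbb E\big[(v_e^2+O(1/n))(\nabla_eg)^2\big]\ge\tfrac12\mathcal E(g),$$

because $\Omega(1)\le v_e\le1/4$. The spectral gap is thus at least $1/2$, which gives the variance bound.

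Since $\min\pi\ge e^{-O(n^2)}$, the dynamics mixes in polynomial time. This remains true after freezing coordinates, so the reduction from counting to sampling [JVV] applies. ∎

## 3. The free energy of a tame family is nearly a polynomial

**Lemma 5.** Let $\Delta\succeq4I$ be diagonal. Let $J\preceq I$ be symmetric, with $|J_{ef}|\le An^{2-|e\cup f|}$. Then $\|(\Delta-J)^{-1}\|_{\infty\to\infty}=O(1)$.

*Proof.* Suppose $\|(\Delta-J)g\|_\infty\le1$. Since $\Delta-J\succeq3I$, we have $\|g\|_2\le n$ and $\|g\|_1\le n^2$. Let $g_i$ be the restriction of $g$ to the pairs containing $i$, and let $M_i\succeq3I$ be the corresponding principal submatrix of $\Delta-J$. For $e=ij$,

$$|(M_ig_i)_e|\le1+A+An^{-1/2}\|g_j\|_2.$$

Square, sum over $j$, and use $\sum_j\|g_j\|_2^2\le2n^2$. This gives $\|g_i\|_2=O(\sqrt n)$ for every $i$. The equation in row $e$ now gives $g_e=O(1)$. ∎

Set $\rho=n^{-1/(q+2)}$. For random variables, $\|\cdot\|_k$ is the $L^k(\pi)$ norm.

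**Lemma 6.** Let $F$ be tame, and let $p\in(0,1)^E$ satisfy $p=\sigma(\nabla F(p))$. For fixed $k$ and $|S|$,

$$\|\partial_eF(x)-\partial_eF(p)\|_k=O(\rho),\qquad \mathbb E(x-p)^S=O(\rho^{|S|}).$$

*Proof.* Suppose $\mathbb Eg=0$ and $\sum_e\|\partial_eg\|_\infty^2\le1$. Lemma 4 applied to $g^k$ gives

$$\mathbb Eg^{2k}\le(\mathbb Eg^k)^2+k^2\,\mathbb E(|g|+1)^{2k-2}.$$

By induction, all fixed moments of $g$ are bounded. So, with $b_e=\mathbb E\,\partial_eF$ and $g_e=\partial_eF-b_e$, we have $\|g_e\|_k=O(n^{-1/2})$.

Say that $g$ has *order $s$* if $\|\partial_Ug\|_k=O(\rho^{s+|U|})$ for all fixed $k$ and $|U|$. Applying $\partial_e$ raises the order by one. Orders add under multiplication, by Hölder's inequality and the rule

$$\partial_e(gg')=(\partial_eg)\,g'|_{x_e=1}+g|_{x_e=0}\,\partial_eg'.$$

Here fixing a coordinate increases an $L^k$ norm by at most a constant factor, because conditional probabilities are bounded below.

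The function $g_e$ has order $1$. Indeed, its derivatives with $1\le|U|\le q$ are $O(1/n)=O(\rho^{q+2})$, and higher ones vanish. Put $p'_e=\sigma(b_e)$ and $a_e=\sigma(b_e+g_e)-p'_e$. Then $a_e$ also has order $1$: to bound $\partial_Ua_e$, expand $\sigma$ to degree $|U|$ and note that the remainder has $L^k$ norm $O(\rho^{|U|+1})$. Consequently $v_e=(p'_e+a_e)(1-p'_e-a_e)$ has order $0$.

For $e\notin U$, conditioning on all coordinates except $e$ gives

$$\mathbb E\big[(x-p')^{U\cup \{e\}}g\big]=\mathbb E\big[(x-p')^U(a_eg+v_e\partial_eg)\big].$$

Each use of this identity removes one factor and raises the order by one. Starting from $g=1$, we get $\mathbb E(x-p')^S=O(\rho^{|S|})$.

Expanding $\partial_eF$ at $p'$ and using (3) now yields $\operatorname{logit}p'_e-\partial_eF(p')=O(\rho)$. Subtract the equation for $p$. The result is $\|(\Delta-J)(p'-p)\|_\infty=O(\rho)$, where $\Delta$ and $J$ are the derivatives of $\operatorname{logit}$ and $\nabla F$ averaged along the segment from $p$ to $p'$. Lemma 5 gives $\|p'-p\|_\infty=O(\rho)$, and both claims follow. ∎

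**Proposition 7.** Let $\mathcal Y\subset\mathbb R^N$ be convex, with $N$ arbitrary. Let $F_w=\sum_Sc_S(w)x^S$ have degree at most $q$ in $x$, where the $c_S$ are real polynomials. Assume that $F_w$ is tame for $w\in\mathcal Y$, and that (2) holds for all complex $w$ within sup-distance $1$ of $\mathcal Y$. Put $Z_w=\sum_xe^{F_w(x)}$.

There is $r=r(A,q)>0$ with the following property. For all $w^0\in\mathcal Y$, $0<\theta\le1/2$ and $D\in\mathbb N$, some real polynomial $P$ of degree at most $D$ satisfies

$$|\log Z_w-P(w)|=O(n^{-1}+n^2\theta^D)\qquad\text{for }w\in\mathcal Y,\ \|w-w^0\|_\infty\le\theta r.$$

*Proof.* **Step 1: a holomorphic fixed point.** Brouwer's theorem gives $p^0=\sigma(\nabla F_{w^0}(p^0))$, with coordinates in $[\sigma(-A),\sigma(A)]$. The map

$$\Gamma(p,w)=\operatorname{logit}p-\nabla F_w(p)$$

is holomorphic and bounded in sup norm on a polydisc of constant radius around $(p^0,w^0)$. On a smaller polydisc, Cauchy's estimates bound its first two derivatives by $O(1)$, as operators in sup norms.

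Its $p$-derivative is $\Delta-J$, where $\Delta_{ee}=1/(p_e(1-p_e))$ and $J=\nabla^2F_w(p)$. By Lemma 5, the value $M_0$ of this matrix at $(p^0,w^0)$ has a bounded inverse. So $p\mapsto p-M_0^{-1}\Gamma(p,w)$ is a contraction of a small ball of constant radius around $p^0$, for all $w$ in

$$\Omega=\{w\in\mathbb C^N:\|w-w^0\|_\infty<r\},$$

if $r\le1/2$ is a small constant. Its fixed point $p=p(w)$ is holomorphic, is real for real $w$, and satisfies $\|p-p^0\|_\infty=O(r)$.

Lemma 5 applies to every principal submatrix of $M_0$. After decreasing $r$, a Neumann series shows that all principal submatrices of $\Delta-J$ have uniformly bounded, holomorphic inverses on $\Omega$.

**Step 2: a recursion for moments.** Put $\xi=x-p(w)$. Expand functions on the cube as $g=\sum_S\hat g(S)\xi^S$, and set $[g]=\sum_S|\hat g(S)|\rho^{|S|}$. All polynomials in $x$ below have bounded degree. Let

$$h_e=\partial_eF_w(x)-\partial_eF_w(p)=\sum_{S\ne\emptyset,\ e\notin S}\partial_{S\cup \{e\}}F_w(p)\,\xi^S.$$

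For every $e$ and every bounded $U$,

$$\Big[h_e\xi^U-\sum_{f\notin U}J_{ef}\,\xi^{U\cup \{f\}}\Big]=O(\rho^{|U|+2}). \tag{4}$$

To see this, use (3). The sets $S$ disjoint from $U$ with $|S|\ge2$ contribute $O(\rho^{|U|+2})$. The sets meeting $U$ have total coefficient $O(1/n)$. After reduction by $\xi_f^2=(1-2p_f)\xi_f+p_f(1-p_f)$, they contribute $O(n^{-1}\rho^{|U|-q})=O(\rho^{|U|+2})$. In particular, $[h_eg]=O(\rho)[g]$.

Let $m_0=3(q+2)$, so that $\rho^{m_0}=n^{-3}$. For $e\notin U$ define

$$R_{e,U}=\Delta_{ee}\sum_{j=1}^{|U|+m_0}\frac{\sigma^{(j)}(\operatorname{logit}p_e)}{j!}\,h_e^j\,\xi^U-\sum_{f\notin U}J_{ef}\,\xi^{U\cup \{f\}}.$$

Since $\Delta_{ee}\sigma'(\operatorname{logit}p_e)=1$, estimate (4) gives $[R_{e,U}]=O(\rho^{|U|+2})$ throughout $\Omega$.

For $w\in\mathcal Y\cap\Omega$ we have $\mathbb E\,\xi^{U\cup \{e\}}=\mathbb E\big((\sigma(\partial_eF_w(x))-p_e)\xi^U\big)$. Taylor's theorem and Lemma 6 turn this into

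$$\sum_{f\notin U}(\Delta-J)_{ef}\,\mathbb E\,\xi^{U\cup \{f\}}=\mathbb ER_{e,U}+O(n^{-3}\rho^{|U|+1})\qquad(e\notin U). \tag{5}$$

Define a linear operator $\mathcal K$ as follows. Set $\mathcal K1=0$. For $S\ne\emptyset$, let $e$ be the first element of $S$ in a fixed order, put $U=S\setminus \{e\}$, and set

$$\mathcal K\xi^S=\sum_{f\notin U}\big(((\Delta-J)|_{E\setminus U})^{-1}\big)_{ef}\,R_{f,U}.$$

This operator depends holomorphically on $w$, maps bounded degree to bounded degree, and satisfies $[\mathcal Kg]=O(\rho)[g]$. For $w\in\mathcal Y\cap\Omega$, inverting (5) gives

$$\mathbb Eg=\hat g(\emptyset)+\mathbb E\,\mathcal Kg+O(n^{-3}[g]).$$

Iterate $m_0$ times, starting from $g=x^S$ with $|S|\le q$. Bound the last term using $|\mathbb Eg'|=O([g'])$, which follows from Lemma 6. We obtain

$$\mathbb Ex^S=m_S(w)+O(n^{-3}),\qquad m_S(w)=\sum_{j<m_0}\widehat{\mathcal K^jx^S}(\emptyset),$$

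where $m_S$ is holomorphic and $O(1)$ on all of $\Omega$.

**Step 3: integration.** Let $w_t=w^0+t(w-w^0)$ and

$$\Psi(w)=\int_0^1\sum_Sm_S(w_t)\,\frac{d}{dt}c_S(w_t)\,dt.$$

By (2) and Cauchy's estimate, $\sum_S|\frac d{dt}c_S(w_t)|=O(n^2)$. So $\Psi$ is holomorphic and $O(n^2)$ on $\Omega$, and $\log Z_w=\log Z_{w^0}+\Psi(w)+O(1/n)$ on $\mathcal Y\cap\Omega$.

By Cauchy's estimate on complex lines through $w^0$, the homogeneous part of $\Psi$ of degree $j$ is $O(n^2\theta^j)$ when $\|w-w^0\|_\infty\le\theta r$. Truncate at degree $D$. ∎

## 4. Covering an ERGM by tame Hamiltonians

Adding a constant to $T$, we may assume $0\le T\le O_B(1)$ on the solid cube.

Consider a partition of $[n]$ into $K$ possibly empty classes, such that covariates within a class differ by at most $\eta$ in sup norm. Let $L$ be a symmetric $n\times n$ matrix with entries in $[0,1]$, where $L_{ij}$ depends only on the classes of $i$ and $j$, including when $i=j$. Define

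$$u(x)=n^{-4}\operatorname{tr}(x-L)^4\in[0,1],\qquad d_{i\kappa}(x)=\frac1n\sum_{j\in\text{class }\kappa}x_{ij}.$$

Note that $\|x-L\|_{\rm op}\le nu^{1/4}$. Dots denote derivatives in the direction of a symmetric matrix $X$ with zero diagonal, and $|X|^2=\sum_{i<j}X_{ij}^2$.

**Lemma 8.** There is $C_0=C_0(B)$, independent of the partition, such that on the solid cube

$$n^2\ddot T\le C_0(u^{1/4}+\eta)|X|^2+C_0Kn\sum_{i,\kappa}d_{i\kappa}(X)^2.$$

*Proof.* Expand each $\beta_H$ into monomials. Then $\ddot T$ is a bounded combination of averages over a uniform map $\phi$. In each average, two distinct edges of $H$ carry $X$, the other edges carry $x$, and the vertices carry monomials in the covariates.

Suppose no factor of a product $\Phi$ involves both $\phi(a)$ and $\phi(b)$. Conditioning on the other vertices, we get

$$\big|\mathbb E_\phi\big((x-L)_{\phi(a)\phi(b)}\Phi\big)\big|\le u^{1/4}(\mathbb E_\phi\Phi^2)^{1/2}. \tag{6}$$

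*Adjacent marked edges $ab,ac$.* Condition on $\phi(a)=i$, and regard the edges at $a$ as vertex weights. Replace $x$ by $L$ on the edges of $H-a$, one at a time. Then replace the covariate monomials at $b$ and $c$ by functions that are constant on classes. By (6), the total error is $O(u^{1/4}+\eta)\,n^{-1}\sum_jX_{ij}^2$.

Since $H$ is simple, all factors other than the two $X$ factors now depend on $\phi(b),\phi(c)$ only through their classes. The remaining average is therefore at most $(\sum_\kappa|d_{i\kappa}(X)|)^2\le K\sum_\kappa d_{i\kappa}(X)^2$ in absolute value. Now average over $i$.

*Disjoint marked edges $ab,a'b'$.* Replace $x$ by $L$ on all other edges, and make the monomials at $b,b'$ constant on classes. The error is $O(u^{1/4}+\eta)n^{-2}|X|^2$. The remaining average has absolute value at most $(n^{-1}\sum_{i,\kappa}|d_{i\kappa}(X)|)^2\le Kn^{-1}\sum_{i,\kappa}d_{i\kappa}(X)^2$. ∎

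For $\chi(t)=(1-t^2)^M$, define

$$G(x)=n^2\big(\chi(u-s)\,T-\Lambda(u-s)^2\big)-\lambda n\sum_{i,\kappa}\big(d_{i\kappa}(x)-y_{i\kappa}\big)^2. \tag{7}$$

**Proposition 9.** There are positive constants $\eta,M,\Lambda,\varepsilon_0$, depending only on $B$, with the following property. For each $K$ there are $\lambda,A,q$ such that the multilinear interpolation of $G$ is tame for all $s\in[0,\varepsilon_0]$ and $y\in[-1,2]^{nK}$. With the partition held fixed, (2) also holds for complex $(z,y)$ within distance $1$ of this range.

*Proof.* **The Hessian of $G$.** Put $R=x-L$. Then

$$n^4\ddot u=8\operatorname{tr}(R^2X^2)+4\operatorname{tr}(RXRX),\qquad |\operatorname{tr}(RXRX)|\le\operatorname{tr}(R^2X^2).$$

So $0\le n^2\ddot u\le24|X|^2$. Enlarge $C_0(B)$ so that $T\le C_0$ and each of $n^2|\ddot T|$, $n^2\dot T^2$, $n^2\ddot u$ is at most $C_0|X|^2$. Choose the constants in this order:

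1. $\eta\le1$, the reciprocal of an integer, with $C_0(\eta^{1/4}+\eta)\le1/8$;
2. an integer $M\ge2$ with $C_0\chi(\eta/2)\le1/8$;
3. $\Lambda$ with $2\Lambda\ge8C_0\chi'^2+C_0|\chi''|$ on $[-1,1]$;
4. a rational $\varepsilon_0\le\eta/2$ with $C_0(2MC_0+2\Lambda)\varepsilon_0\le1/8$.

With $t=u-s$, the second derivative of $\chi(t)T-\Lambda t^2$ is

$$\chi\ddot T+(\chi'T-2\Lambda t)\,\ddot u+\big(2\chi'\dot T\dot u+(\chi''T-2\Lambda)\dot u^2\big).$$

We bound the three terms after multiplying by $n^2$.

- The first is at most $|X|^2/8+C_0Kn\sum d_{i\kappa}(X)^2$. This follows from Lemma 8 if $u\le\eta$, and from the choice of $M$ otherwise.
- The second is nonpositive if $t\ge0$, and at most $|X|^2/8$ if $-\varepsilon_0\le t<0$.
- The third is at most $|X|^2/8$, since $2\chi'\dot T\dot u\le\dot T^2/(8C_0)+8C_0\chi'^2\dot u^2$.

Taking $\lambda=C_0K$ gives $\nabla^2G\preceq\frac38I$.

**Derivative bounds.** Call $n^{-v(H)}\sum_\phi\prod_aw_a(\phi(a))\prod_{ab\in E(H)}x_{\phi(a)\phi(b)}$ a *density* if $H$ is simple and of bounded size and the weights $w_a$ are bounded. Products of densities are densities. So $G/n^2$ is a bounded combination of densities, also for complex $(z,y)$. The bounds now depend on $K$.

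Differentiation prescribes the images of distinct edges of $H$. If these edges span $j$ vertices, their contribution to the derivative of $G$ is $O(n^{2-j})$. If two distinct edges have the same image, then $\phi$ identifies two of their vertices. Hence, for $e\ne f$,

$$\partial_SG=O(n^{2-|\bigcup S|}),\qquad \partial_e^2\partial_fG=O(n^{1-|e\cup f|}).$$

Let $F$ be the multilinear interpolation of $G$. At a corner of the cube, $\partial_SF$ is an average of $\partial_SG$ over a face. This gives (2) at corners. It also shows that $\nabla^2F-\nabla^2G$ has absolute row sums $O(1/n)$ at corners, using $\partial_e^2G=O(1/n)$ for the diagonal. So $\nabla^2F\preceq I$ there. Both bounds extend to the solid cube by multilinearity. ∎

Divide $[0,1]^B$ into cells of side $\eta$, and fix an integer $k\ge81/\varepsilon_0^2$. Given a graph $x$ and a $k$-set $I\subset[n]$, classify each vertex $j$ by the cell of $z_j$ and the vector $(x_{ij})_{i\in I}$. This gives $K=2^k\eta^{-B}$ classes. There is no circularity, because $\varepsilon_0$ does not depend on $K$.

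The next lemma is the compression step of [EG], with column sampling in place of a random projection.

**Lemma 10.** For every graph $x$ there are a $k$-set $I$ and a matrix $L$, constant on the resulting blocks and with entries in $\{0,1/k,\dots,1\}$, such that $u(x)\le\varepsilon_0$.

*Proof.* Choose $k$ independent uniform columns $x_{i_1},\dots,x_{i_k}$. Computing variances entrywise,

$$\mathbb E\Big\|\frac{x^2}{n}-\frac1k\sum_lx_{i_l}x_{i_l}^{\mathsf T}\Big\|_F^2\le \frac{n^2}{k}.$$

Fix a choice satisfying this bound, and let $I$ contain its indices. Let $\Pi$ be the orthogonal projection onto vectors constant on classes. The chosen columns lie in its range. So $\Pi g=0$ implies $\|xg\|_2^2\le n^2k^{-1/2}\|g\|_2^2$, and hence $\|x-\Pi x\Pi\|_{\rm op}\le2nk^{-1/4}$.

Round the block averages $\Pi x\Pi$ to obtain $L$. Then $\|x-L\|_{\rm op}\le3nk^{-1/4}$ and $\|x-L\|_F\le n$, so $u\le9k^{-1/2}\le\varepsilon_0$. ∎

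## 5. Proof of Theorem 1

Round the covariates and coefficients to multiples of $n^{-2}$. This changes $n^2T$ by $O(1)$. We build (7) from the rounded instance, but in (8) and (9) we use the original $T$.

### The mixture

Let $Y=\frac1n\mathbb Z\cap[-1,2]$. A *chart* $c$ consists of:

- a $k$-set $I$ and a graph on $I$;
- a symmetric $K\times K$ table with entries in $\{0,1/k,\dots,1\}$, specifying $L$;
- a number $s\in\frac1n\mathbb Z\cap[0,\varepsilon_0]$;
- vectors $y_i\in Y^K$ for $i\in I$.

There are polynomially many charts. A *labelling* $\omega$ assigns to each $j\notin I$ an adjacency vector $\tau_j\in\{0,1\}^I$ and a vector $y_j\in Y^K$.

A pair $(c,\omega)$ determines the edges meeting $I$, the partition, and the function (7). Freezing those edges gives a tame Hamiltonian. Write $Z_{c,\omega}$ for its partition function and $\pi_{c,\omega}$ for its law on graphs.

Let $W(x)$ be the sum of $e^{G(x)}$ over all pairs $(c,\omega)$ whose frozen edges agree with $x$. The sum over $y$ factorizes, so $W(x)$ can be computed in polynomial time. Put $\vartheta=\sum_{|j|\le2n}e^{-\lambda j^2/n}$ and $\Theta=\vartheta^{nK}$. Then, for every graph $x$,

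$$\Omega(1)\le\frac{W(x)}{\Theta\, e^{n^2T(x)}}\le n^{O(1)}. \tag{8}$$

Indeed, $d_{i\kappa}(x)\in\frac1n\mathbb Z\cap[0,1]$, so the sum over each $y_{i\kappa}$ lies between $(1-n^{-2})\vartheta$ and $\vartheta$. The upper bound now follows from $\chi\le1$ and $T\ge0$. For the lower bound, take $I$ and $L$ from Lemma 10, and take $s=\lfloor nu\rfloor/n$.

### Grouping the components

Fix $c$. As a function of the triples $(\tau_j,z_j,y_j)$, $j\notin I$, the quantity $Z_{c,\omega}$ is symmetric, because permuting the triples only relabels vertices.

Let $r$ be given by Proposition 7. Divide $[0,1]^B\times[-1,2]^K$ into $O(1)$ boxes of side at most $r$, refining the covariate cells. The *type* of $j$ consists of $\tau_j$ and the box containing $(z_j,y_j)$. Put $D=\lceil3\log_2n\rceil$. The *signature* of $\omega$ is the list of power sums

$$\sum_{j\text{ of a given type}}(z_j,y_j)^\alpha,\qquad 0\le|\alpha|\le D,$$

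over all types.

**Claim.** If $\omega$ and $\omega'$ have the same signature, then $|\log Z_{c,\omega}-\log Z_{c,\omega'}|\le2$.

The two labellings have equally many vertices of each type. After permuting the second list of triples, their types agree vertex by vertex. Both lists $(z_j,y_j)_j$ then lie in one product $\mathcal Y$ of closed boxes, on which we hold the partition fixed.

Apply Propositions 9 and 7 at the centre of $\mathcal Y$, with $\theta=1/2$. They give a polynomial of degree at most $D$ that is within $1$ of the log partition function on $\mathcal Y$. Averaging this polynomial over type-preserving permutations keeps the bound. The average is a combination of monomials summed over distinct indices of prescribed types. By inclusion–exclusion on coinciding indices, it is a polynomial in the power sums of degree at most $D$. This proves the claim.

There are $O(D^{B+K})$ power sums. Each takes $n^{O(D)}$ possible values, as does each of its partial sums. So there are $\exp(O((\log n)^{B+K+1}))$ partial signatures.

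Signatures are additive over vertices. Dynamic programming over the vertices therefore counts the labellings with each signature and finds a representative of each. A backward pass through the table samples a uniform labelling with a prescribed signature in polynomial time.

Using Lemma 4, estimate the partition function of each representative within a factor $2$. By taking medians, all estimates are correct except with probability $2^{-n^2}$. If $\varepsilon<10\cdot2^{-n^2}$, we simply enumerate all graphs instead.

Give each $(c,\omega)$ the estimate $\widehat Z_{c,\omega}$ of its representative. By the claim, it is within a factor $20$ of $Z_{c,\omega}$. Compute $Q=\sum_{c,\omega}\widehat Z_{c,\omega}$ from the table, storing the cumulative weights of the groups. This ends the quasi-polynomial preprocessing.

### Sampling and counting

Draw $(c,\omega)$ with probability $\widehat Z_{c,\omega}/Q$, draw $x\sim\pi_{c,\omega}$, and set

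$$R=\frac{Z_{c,\omega}}{\widehat Z_{c,\omega}}\cdot\frac{\Theta\,e^{n^2T(x)}}{W(x)}. \tag{9}$$

By the definition of $W$, every graph $x_0$ satisfies

$$\mathbb E\big(R\,\mathbf 1_{x=x_0}\big)=\Theta\,e^{n^2T(x_0)}/Q.$$

By (8), $R$ is at most a constant $C_1$. Also $Q\le20\sum_xW(x)\le n^{O(1)}\Theta Z$, so $\mathbb ER=\Theta Z/Q\ge n^{-O(1)}$.

Accepting $x$ with probability $R/(2C_1)$ therefore produces a sample from $\mu$ in polynomially many trials on average. Averaging $\operatorname{poly}(n,1/\varepsilon)$ copies of $R$ estimates $Z$.

To implement this, cap the number of trials at $\operatorname{poly}(n,1/\varepsilon)$. In each trial, use Lemma 4 to draw $x$ and to estimate $Z_{c,\omega}$ within a factor $1\pm\varepsilon/10$. Make the sampling errors and failure probabilities sum to at most $\varepsilon/10$ over all trials. Polynomially many bits suffice for the arithmetic. ∎

## 6. Proof of Theorem 2

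We may assume that no $H$ has isolated vertices. We may also assume that $\beta_H>0$ for some $H$ with $e(H)\ge2$, since otherwise the edges are independent.

**Lemma 11.** There is a rational $\gamma\in(0,1/5]$ such that the following event $\mathcal G$ has probability $1-e^{-\Omega(\sqrt n)}$ under $\mu$. For some $t\in\{0,1/n,\dots,1\}$, the constant matrix $L\equiv t$ gives $u(x)\le\varepsilon_0$, and $|\deg(i)/n-t|\le n^{-\gamma}$ for every $i$.

*Proof.* Let $h$ be the binary entropy in nats, and put

$$\psi(t)=\sum_H\beta_Ht^{e(H)}+\tfrac12h(t),\qquad \varphi(t)=\sigma\Big(2\sum_H\beta_He(H)\,t^{e(H)-1}\Big).$$

The function $\psi$ has finitely many maximizers, all in $(0,1)$, and $\varphi(t)-t$ has the sign of $\psi'(t)$. Chatterjee and Diaconis [CDi, Theorems 3.2, 4.1, 4.2] proved the following. For each fixed $\delta>0$, with probability $1-e^{-\Omega(n^2)}$, the graph is within cut distance $\delta$ of a constant $p$ maximizing $\psi$.

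Fix such a $p$. Write $N(U)$ for the common neighbourhood of a vertex set $U$, with $N(\emptyset)=[n]$.

**Step 1: no exceptional vertices.** This is a cavity argument, as in [BNN], but it needs no nondegeneracy. Set

$$g(\alpha)=\sum_H\beta_H\sum_{a\in V(H)}\alpha^{\deg a}\,p^{e(H)-\deg a}.$$

For $t=\alpha/p\ne1$, the ratio $(t^j-1)/j$ is strictly increasing in $j$. So $\sum_a(t^{\deg a}-1)\le2(t^{e(H)}-1)$, with equality for a single edge and strict inequality otherwise. Hence, for $\alpha\ne p$,

$$g(\alpha)+h(\alpha)-g(p)-h(p)<2(\psi(\alpha)-\psi(p))\le0. \tag{10}$$

Fix $U$ with $|U|\le B$. Condition on the graph outside $U$, and suppose it is within cut distance $2\delta$ of $p$. Let $\nu$ be the empirical law of the vectors $(x_{ij})_{i\in U}$, $j\notin U$, and let $\alpha_i$ be its coordinate means.

Maps sending at least two vertices into $U$ contribute $O(1)$ to $n^2T$. By the counting lemma, maps sending exactly one vertex into $U$ contribute $n\sum_{i\in U}g(\alpha_i)+O(\delta n+1)$. Counting configurations, the conditional weight of $\nu$ is proportional to

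$$\exp\Big(n\Big(\sum_{i\in U}g(\alpha_i)+\operatorname{Ent}(\nu)+O(\delta)\Big)+O(\log n)\Big).$$

By (10) and subadditivity of entropy, the main term has the unique maximizer $\operatorname{Bernoulli}(p)^{\otimes U}$.

Given $\tau>0$, choose $\delta$ small and take a union bound over $U$. Outside an event of probability $e^{-\Omega(n)}$, a graph that is $\delta$-close to $p$ satisfies $\big||N(U)|/n-p^{|U|}\big|\le\tau$ for all $|U|\le B$.

**Step 2: conditional edge probabilities.** Let $P_e(x)$ be the conditional probability of $e$ given all other edges. Suppose that

$$a^{|U|}-\tau\le|N(U)|/n\le b^{|U|}+\tau\qquad\text{for all }|U|\le B. \tag{11}$$

Count copies of $H$ through $e$ by embedding one vertex at a time. Since the weights of graphs with at least two edges are nonnegative,

$$\varphi(a)-O(\tau+1/n)\le P_e\le\varphi(b)+O(\tau+1/n). \tag{12}$$

In particular, Step 1 places every $P_e$ within an arbitrarily small constant of $\varphi(p)=p$.

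**Step 3: a polynomial rate.** We use [Cha, Theorem 1.5]. Let $(X,X')$ be exchangeable, let $\Phi$ be antisymmetric, and put $f(X)=\mathbb E(\Phi(X,X')\mid X)$. If $\frac12\mathbb E\big(|(f(X)-f(X'))\Phi(X,X')|\,\big|\,X\big)\le C'$, then $\Pr(|f(X)|\ge t)\le2e^{-t^2/(2C')}$.

Fix $i\notin U$. Condition on the edges not containing $i$, which determine $N'=N(U)\setminus\{i\}$. Obtain $X'$ by resampling $X_{ij}$ for a uniform $j\in N'$, and take $\Phi=|N'|\sum_{j\in N'}(X_{ij}-X'_{ij})$. Then $f=\sum_{j\in N'}(X_{ij}-P_{ij})$. Changing one edge changes each $P_{ij}$ by $O(1/n)$, so $C'=O(n)$. With probability $1-e^{-\Omega(\sqrt n)}$, all these sums with $|U|<B$ are at most $n^{3/4}$ in absolute value.

We finish with the minimum–maximum argument of [EG]. Put $a=\min_eP_e$ and $b=\max_eP_e$. Induction on $|U|$ gives (11) with $\tau=O(n^{-1/4})$. By (12),

$$a\ge\varphi(a)-O(n^{-1/4}),\qquad b\le\varphi(b)+O(n^{-1/4}).$$

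Since $p$ is a strict local maximum of the analytic function $\psi$, there are an integer $m\ge1$ and $c>0$ with $(t-\varphi(t))\operatorname{sign}(t-p)\ge c|t-p|^m$ near $p$. By Step 2, both $a$ and $b$ lie in this neighbourhood. So every $P_e$, and hence every normalized degree, is $p+O(n^{-1/(4m)})$.

Take $\gamma=1/(5m)$, using the largest $m$ over all maximizers, and take $t=\lfloor np\rfloor/n$. The counting lemma gives $u=O(\delta+1/n)\le\varepsilon_0$ for small $\delta$. ∎

If $\varepsilon<e^{-n^{1/3}}$, the running time in Theorem 1 is already polynomial in $1/\varepsilon$. Otherwise $\mu(\mathcal G^c)=o(\varepsilon)$, and we modify Section 5 as follows.

Take $I=\emptyset$ and $K=1$. A chart is a pair $(t,s)$, with $L\equiv t$. Restrict the labels to $y_i\in\frac1n\mathbb Z$ with $|y_i-t|\le2n^{-\gamma}$. The upper bound in (8) still holds for every graph. The lower bound holds on $\mathcal G$, because each sum over $y_i$ retains all terms $e^{-\lambda j^2/n}$ with $|j|\le n^{1-\gamma}$.

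Proposition 7 now applies at $w^0=(t,\dots,t)$ with $\theta=2n^{-\gamma}/r$. So the constant degree $D=\lceil3/\gamma\rceil$ suffices, with a single type. There are only polynomially many signatures $(\sum_iy_i^j)_{j\le D}$.

Finally, replace $R$ by $R\mathbf 1_{\mathcal G}$. Membership in $\mathcal G$ can be tested in polynomial time. The algorithm then samples from $\mu(\cdot\mid\mathcal G)$ and estimates $Z\mu(\mathcal G)$ in time $\operatorname{poly}(n,1/\varepsilon)$. ∎

## 7. Proof of Theorem 3

Max-Cut is NP-hard. So the hypothesis gives $c_0>0$ such that Max-Cut, on graphs with at most $N$ vertices and $N$ edges, has no randomized algorithm with running time $\exp(O(N^{c_0}))$. Let $J$ be the signed edge–vertex incidence matrix of such a graph, padded to size $N\times N$. Then

$$\mathrm{OPT}:=\max_{s,s'\in[-1,1]^N}s^{\mathsf T}Js'$$

is twice the maximum cut.

Fix an integer $\ell\ge5C/c_0$, and pad so that $N=b^\ell$ for a large integer $b$. Implied constants may depend on $\ell$.

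### Encoding $J$ in bounded dimension

Enumerate $\{1\}\times\{1/b,\dots,1\}^\ell$ as $\zeta_1,\dots,\zeta_N$. Let $j\in\{\ell b,\ell b+1\}$ be odd, let $\epsilon=2^{-b^2}$, and put $\mathcal A=\{0,\epsilon,\dots,j\epsilon\}^{\ell+1}$. We construct rational functions $\nu_u:\mathcal A\to\mathbb Q$ with $|\nu_u|\le2^{O(b^3)}$ and

$$\Big|\sum_{\alpha\in\mathcal A}\nu_u(\alpha)\,\sigma(\langle\zeta_{u'},\alpha\rangle)-\mathbf 1_{u=u'}\Big|\le2^{-b}. \tag{13}$$

For a multi-index $\kappa$ with $|\kappa|=j$, take the forward difference of order $\kappa$ and step $\epsilon$ of $\alpha\mapsto\sigma(\langle\zeta,\alpha\rangle)$ at $0$, and divide by $\epsilon^j$. The result is an average of $\zeta^\kappa\sigma^{(j)}(t)$ over $t\in[0,j\epsilon]$. By Cauchy's estimate it equals $\zeta^\kappa\sigma^{(j)}(0)+O(\epsilon\,2^{O(b\log b)})$.

The number $\sigma^{(j)}(0)$ is nonzero, as are all odd Taylor coefficients of $\tanh$. It is a multiple of $2^{-j-1}$, since $\sigma^{(j)}$ is an integer polynomial in $\sigma$ of degree $j+1$.

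The product Lagrange polynomial of the grid point $\zeta_u$ has degree at most $j$, and its coefficients have absolute sum at most $(2b)^{\ell b}$. Homogenize it to degree $j$ using the first coordinate. The corresponding combination of finite differences, divided by $\sigma^{(j)}(0)$, gives (13).

Put $\nu(\alpha,\alpha')=\sum_{u,u'}J_{uu'}\nu_u(\alpha)\nu_{u'}(\alpha')$ and

$$\widetilde J_{uu'}=\sum_{\alpha,\alpha'}\nu(\alpha,\alpha')\,\sigma(\langle\zeta_u,\alpha\rangle)\,\sigma(\langle\zeta_{u'},\alpha'\rangle).$$

By (13), $\sum_{u,u'}|\widetilde J_{uu'}-J_{uu'}|=O(N^42^{-b})=o(1)$.

### The model

Let $m=N|\mathcal A|^22^{b^5}$ and $n=4m$. Split the vertices into four sets $S,S',R,P$ of size $m$.

In each of $S$ and $S'$, give every grid point to $m/N$ vertices, and write $\zeta(i)$ for the point given to $i$. In $P$, give every pair in $\mathcal A^2$ to equally many vertices. A vertex $a\in P$ with pair $(\alpha_a,\alpha'_a)$ also receives the weight $w_a=2^{-b^4}\nu(\alpha_a,\alpha'_a)$. Thus $w_*:=\max_a|w_a|\le2^{-b^4+O(b^3)}$.

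Define

$$M_i=\frac1m\sum_{r\in R}(2x_{ir}-1),\qquad Y_a=\frac1m\sum_{i\in S}M_ix_{ia},\qquad Y'_a=\frac1m\sum_{i\in S'}M_ix_{ia}.$$

The Hamiltonian is $f_0+f_1$, where

$$f_0=m\sum_{i\in S\cup S'}M_i^2+\sum_{i\in S,\,a\in P}\langle\zeta(i),\alpha_a\rangle x_{ia}+\sum_{i\in S',\,a\in P}\langle\zeta(i),\alpha'_a\rangle x_{ia},$$

$$f_1=m\sum_{a\in P}w_aY_aY'_a.$$

This equals $n^2T$ for a $T$ of the form (1). The covariates are the four set indicators, $\zeta$, $\alpha$, $\alpha'$ and $(1+w)/2$. The graphs $H$ are subgraphs of the five-vertex path, and the polynomials $\beta_H$ depend only on $\ell$.

### Analysis

Under the law proportional to $e^{f_0}$, the $M_i$ are independent Curie–Weiss magnetizations. The edges $ia$ are independent of them and of each other, with means $\sigma(\langle\zeta(i),\alpha_a\rangle)$ for $i\in S$ and $\sigma(\langle\zeta(i),\alpha'_a\rangle)$ for $i\in S'$. The partition function $Z_0$ factorizes and can be computed in polynomial time.

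Let $s_i$ be the sign of $M_i$, with $\operatorname{sign}0=1$. Every sign vector has probability $e^{-O(m)}$. The function $t^2+h((1+t)/2)$ has exactly two maximizers $\pm m_*$, where $m_*=\tanh(2m_*)>0$, and both are nondegenerate. Stirling's formula gives

$$\Pr(M_i=t\mid s_i)\le m^{O(1)}e^{-cm(t-m_*s_i)^2}. \tag{14}$$

Let $\bar s,\bar s'\in[-1,1]^N$ be the average signs over the groups in $S$ and $S'$. Replacing each $M_i$ by $m_*s_i$, and each $x_{ia}$ by its mean, turns $f_1$ into $\Gamma\,\bar s^{\mathsf T}\widetilde J\bar s'$, where

$$\Gamma=\frac{m_*^2\,m^2\,2^{-b^4}}{N^2|\mathcal A|^2}=n^{2-o(1)}.$$

The error of this replacement is at most

$$\Xi=w_*m\Big(\sum_{a\in P}(|X_a|+|X'_a|)+\sum_{i\in S\cup S'}|M_i-m_*s_i|\Big).$$

Here $X_a=m^{-1}\sum_{i\in S}M_i(x_{ia}-\mathbb Ex_{ia})$, and $X'_a$ is defined likewise with $S'$.

Given all the $M_i$, the variables $X_a,X'_a$ are independent, and Hoeffding's lemma gives $\mathbb Ee^{w_*m|X_a|}\le2e^{w_*^2m/8}$. Together with (14), this yields

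$$\log\mathbb E(e^\Xi\mid s)=O(w_*^2m^2+m\log m)=o(\Gamma).$$

By Jensen's inequality, also $\log\mathbb E(e^{-\Xi}\mid s)\ge-o(\Gamma)$. So, uniformly in $s$, the total weight under $f_0+f_1$ of the graphs with sign vector $s$ is

$$Z_0\exp\big(\Gamma(\bar s^{\mathsf T}J\bar s'+o(1))\big).$$

There are only $4^m=e^{o(\Gamma)}$ sign vectors. Therefore

$$\log Z=\log Z_0+\Gamma(\mathrm{OPT}+o(1)),$$

and a sample from the model satisfies $\mathrm{OPT}-\frac12<\bar s^{\mathsf T}J\bar s'\le\mathrm{OPT}$ with probability $1-o(1)$.

Either algorithm in Theorem 3 would thus determine the integer $\mathrm{OPT}$ with probability at least $3/4-o(1)$. Its running time, including the reduction, would be $\exp(O(b^{5C}))\le\exp(O(N^{c_0}))$. This contradicts the hypothesis. ∎
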